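\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\co{\colon\thinspace}
\def\PU{\mathrm{PU}(2,1)}
\def\Im{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{\bf Surface groups with infinitely many cusps\\
in the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct discrete subgroups of $\PU$ that are isomorphic to closed surface
groups, of any large genus, and have infinitely many conjugacy classes of
maximal parabolic subgroups. Thus the finiteness theorems of Ahlfors and
Sullivan fail in the complex hyperbolic plane, even for surface groups and for
free groups of finite rank.
\end{abstract}

\section{Introduction}
The structure theory of classical Kleinian groups starts from two finiteness
theorems. Let $\Gamma$ be a finitely generated discrete subgroup of
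$\mathrm{PSL}(2,\mathbb C)$ with domain of discontinuity $\Omega(\Gamma)$. Then
$\Omega(\Gamma)/\Gamma$ has finite type by L.~Ahlfors~\cite{Ahl}, and $\Gamma$
has finitely many conjugacy classes of maximal parabolic subgroups by
D.~Sullivan~\cite{Sul}. For a closed surface group of genus $g$ there are at
most $6g-6$ such classes.

Now let $M$ be a closed orientable surface of genus $g\ge2$, and consider
faithful discrete representations $\rho\co\pi_1(M)\to\PU$. W.~Goldman,
M.~Kapovich and B.~Leeb~\cite{GKL} found convex cocompact ones for all
admissible even values of the Toledo invariant $\tau(\rho)$. Answering a
question of Goldman, I.~Belegradek~\cite{Bel} showed that the image of $\rho$
may contain parabolic elements, which are called {\it accidental}. His groups
are geometrically finite and have one cusp, and he observed that several cusps
can be produced in the same way. We prove that the number of cusps need not be
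finite.

\begin{thm}\label{main}
If the genus of $M$ is large enough, then there is a faithful discrete
representation $\rho\co\pi_1(M)\to\PU$ whose image $\Gamma$ has infinitely many
conjugacy classes of maximal parabolic subgroups. The $3$-manifold
$\Omega(\Gamma)/\Gamma$ has infinitely many ends of the form
$T^2\times[0,\infty)$, its first Betti number is infinite, and $\tau(\rho)=0$.
\end{thm}

In particular $\Gamma$ is geometrically infinite~\cite{Bow}. The proof has two
parts. The first is an explicit example.

\begin{thm}\label{free}
There is a discrete subgroup $F$ of $\PU$ which is free of finite rank, has
infinitely many conjugacy classes of maximal parabolic subgroups, and preserves
a component of $\Omega(F)$. The first Betti number of $\Omega(F)/F$ is infinite.
\end{thm}

The second is a general way to pass from free groups to surface groups.

\begin{thm}\label{closing}
Let $F$ be a discrete subgroup of $\PU$ which is free of finite rank $\ge2$ and
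preserves a component of $\Omega(F)$. If the genus of $M$ is large enough, then
there is a faithful discrete representation $\rho\co\pi_1(M)\to\PU$ with
$\tau(\rho)=0$ whose image contains $F$ as a retract.
\end{thm}

The closest earlier results concern real hyperbolic spaces. Kapovich and
L.~Potyagailo~\cite{KP,Kap1} showed that both finiteness theorems fail in
$\mathbf H^4_{\mathbb R}$, and examples with infinitely many cusps of maximal
rank in higher dimensions are given in~\cite{IMM}. The groups of~\cite{KP,Kap1}
are assembled from fiber groups of hyperbolic $3$-manifolds. That source is not
available here, because $\mathbf H^2_{\mathbb C}$ contains no totally geodesic
$\mathbf H^3_{\mathbb R}$. Kapovich~\cite{Kap2} did find finitely generated
geometrically infinite subgroups of $\PU$, but they are not finitely presented,
have no parabolics, and have empty domain of discontinuity. See~\cite{Kap3} for
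a survey.

We have not estimated the genus in Theorem~\ref{main}. We also do not know
whether the representations we obtain are limits of convex cocompact ones.

The group $F$ is the kernel of a homomorphism onto $\mathbb Z$, defined on a
subgroup of index six in a group $G$. The group $G$ is generated by two
Heisenberg translations and by complex reflections of orders $2$ and $3$, whose
mirrors are arranged along two slabs of a Heisenberg lattice. The slabs touch.
The parabolic element at a point of contact lies in $F$, and its conjugacy class
splits into infinitely many classes of $F$. This last mechanism is the one used
in~\cite{KP,Kap1,IMM}.

That $F$ is free of finite rank is proved by the Morse theory of M.~Bestvina and
N.~Brady~\cite{BB}, with a height function modelled on those of K.~Jankiewicz,
S.~Norin and D.~Wise~\cite{JNW}. A discrete right-angled group of complex
reflections with Menger curve limit set was found earlier by
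J.~Granier~\cite{Gra}. Theorem~\ref{closing} realizes the reflection trick of
M.~Davis~\cite{Dav} by necklaces of small mirrors, in the spirit
of~\cite{GLT,DG}. As in~\cite{Bel}, discreteness comes from a topological
combination argument, so no fundamental polyhedron has to be determined. All
numerical estimates below concern explicit algebraic numbers and can be checked
by hand.

\section{Complex reflections and Cygan balls}
We recall what is needed about the sphere
$S=\partial_\infty\mathbf H^2_{\mathbb C}$; details are in~\cite{Gol}. Give
$\mathbb C^3$ the Hermitian form
$\langle X,Y\rangle=X_1\overline Y_3+X_2\overline Y_2+X_3\overline Y_1$. For
$p=(z,v)\in\mathbb C\times\mathbb R$ and $r\ge0$ put
\[N(p,r)=(r^2-|z|^2+iv,\ \sqrt2\,z,\ 1),\qquad q=(1,0,0).\]
The null vectors $N(p,0)$ and $q$ identify $S$ with
$(\mathbb C\times\mathbb R)\cup\{\infty\}$. We call $z=x+iy$ the
{\it projection} of $p$. For $p'=(z',v')$ set
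\[m(p,p')=v-v'+2\Im(z\overline{z'}).\]
Then $\langle q,N(p,r)\rangle=1$ and
\begin{equation}\label{gram}
\langle N(p,r),N(p',r')\rangle=r^2+r'^2-|z-z'|^2+i\,m(p,p').
\end{equation}
It is immediate from the definition of $m$ that
\begin{equation}\label{three}
|m(p,p'')-m(p,p')-m(p',p'')|\le2|z-z'|\,|z'-z''|.
\end{equation}

The {\it Cygan metric} is $d(p,p')=(|z-z'|^4+m(p,p')^2)^{1/4}$. It is preserved
by the Heisenberg translations
$(z,v)\mapsto(z+z_0,\,v+v_0+2\Im(z_0\bar z))$, by rotations of $z$, and by
$(z,v)\mapsto(\bar z,-v)$. Any element of $\PU$ fixing $\infty$ multiplies $d$
by a constant, and covers a similarity of $\mathbb C$ with the same ratio.

A curve is {\it horizontal} if $dv=2(y\,dx-x\,dy)$ along it. Smooth horizontal
curves are the Legendrian curves of the invariant contact structure on $S$. The
straight segment from $p$ to $p'$ is horizontal iff $m(p,p')=0$. Along the
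horizontal lift of a closed plane curve of signed area $A$, the coordinate $v$
changes by $-4A$.

Suppose $g\in\mathrm U(2,1)$ moves $\infty$, and let
$r_g=|\langle gq,q\rangle|^{-1/2}$. Since $g$ preserves the form, (\ref{gram})
gives $d(gp,g\infty)\,d(p,g^{-1}\infty)=r_g^2$. For a given $\alpha>0$ consider
the balls
\begin{equation}\label{balls}
A_g=\{p\co d(p,g^{-1}\infty)\le\alpha r_g\},\qquad
B_g=\{p\co d(p,g\infty)<r_g/\alpha\}.
\end{equation}
Then $g(S\setminus A_g)=B_g$.

Let $N=N(p,r)$ with $r>0$, and let $\zeta\ne1$ be a root of unity. The map
$X\mapsto X+(\zeta-1)\langle X,N\rangle N/2r^2$ is the {\it complex reflection}
with center $p$, radius $r$ and multiplier $\zeta$. Its fixed points in $S$ are
the points $p'$ with $|z-z'|=r$ and $m(p,p')=0$. Reflections whose vectors $N_s$
are pairwise orthogonal commute, and their product $g$ satisfies
\begin{equation}\label{center}
gq=q-\sum\kappa_sN_s,\qquad r_g=\Bigl|\sum\kappa_s\Bigr|^{-1/2},\qquad
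\text{where }\ \kappa_s=\frac{1-\zeta_s}{2r_s^2}.
\end{equation}

\section{A combination lemma}\label{sec:comb}
Let $\mathcal G$ be a graph without triangles, possibly infinite, with an
integer $n_s\ge2$ attached to each vertex $s$. Its {\it graph product} is
\[W=\langle R_s\mid R_s^{n_s}=1,\ \ R_sR_t=R_tR_s\text{ for adjacent }s,t\rangle.\]
Call an element of $W$ {\it simple} if it equals $R_s^k$, or $R_s^kR_t^l$ with
$s,t$ adjacent, where the factors are nontrivial. Its {\it support} is the
vertex $s$ or the edge $st$. An ordered pair $(g,g')$ of simple elements is
{\it admissible} if their supports are disjoint and, in case $g$ is supported on
a single vertex $s$, no vertex in the support of $g'$ is adjacent to $s$. This
relation is not symmetric, and we shall exploit the asymmetry.

Every $w\ne1$ has a {\it normal form} $w=g_1\cdots g_k$ in which the $g_j$ are
simple and the pairs $(g_j,g_{j+1})$ are admissible (cf.~\cite{Gre}). To get it,
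write $w$ as a product of the least possible number of syllables $R_s^k$, let
$g_1$ be the product of all syllables that can be moved to the front by
commutations, and repeat with the rest of the word.

As usual, a set $U$ is {\it precisely invariant} under a subgroup $J$ of a group
$H$ if $JU=U$ and $hU\cap U=\emptyset$ for all $h\in H\setminus J$.

\begin{lem}\label{comb}
Let a discrete group $H<\PU$ act on $\mathcal G$ preserving the numbers $n_s$,
and suppose that the inclusion of $H$ is extended to a homomorphism
$W\rtimes H\to\PU$. Suppose that for each simple $g$ we have sets
$A_g,B_g\subset S$ with $g(S\setminus A_g)\subset B_g$, that
$A_g\cap B_{g'}=\emptyset$ for all admissible $(g,g')$, and that the union $E$
of all these sets is $H$-invariant. Then:

{\rm(1)} if $w=g_1\cdots g_k$ is a normal form, then
$w(S\setminus A_{g_k})\subset B_{g_1}$;

{\rm(2)} an element of $W\rtimes H$ that maps some point of $S\setminus E$ into
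$S\setminus E$ belongs to $H$;

{\rm(3)} if $S\setminus E$ contains a nonempty open set $U$ which is precisely
invariant under the trivial subgroup of $H$, then $W\rtimes H\to\PU$ is
faithful and discrete.
\end{lem}
\begin{proof}
Since $B_{g_{j+1}}\subset S\setminus A_{g_j}$, (1) follows by induction. So for
$w\neq1$ and $h\in H$ we have $wh(S\setminus E)\subset E$, which is (2). By (2),
every nontrivial element of $W\rtimes H$ moves $U$ off itself, and (3) follows.
\end{proof}

\section{Main construction}
Consider the Heisenberg lattice
\[L=\{(x+iy,v)\co x,y\in\mathbb Z,\ v\in2xy+4\mathbb Z\}.\]
It is preserved by translations by its own points, by the rotation through
$\pi/2$, and by $(z,v)\mapsto(\bar z,-v)$. For $p,p'\in L$ we have
\begin{equation}\label{mod}
m(p,p')\equiv2(x-x')(y-y')\pmod 4.
\end{equation}
Define two {\it slabs}
\begin{align*}
L_-&=\{(z,v)\co(z,v)\in L,\ -7\le x+y\le-1\},\\
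L_+&=\{(z,v+2)\co(z,v)\in L,\ 1\le x+y\le7\}.
\end{align*}
Let $\mathcal G$ be the graph with vertex set $L_-\cup L_+$ in which $p,p'$ are
adjacent if $|z-z'|=1$ and $m(p,p')=0$. We regard its edges as horizontal
segments. No edge joins the two slabs. By (\ref{mod}), the projection makes
$\mathcal G$ an infinite cyclic cover of two diagonal strips of the square grid.
A vertex is {\it even} or {\it odd} according to the parity of $x+y$, so every
edge has one end of each kind.

For a vertex $s$, let $R_s$ be the complex reflection with center $s$ and radius
$1/\sqrt2$, with multiplier $e^{2\pi i/3}$ if $s$ is even and $-1$ if $s$ is
odd. By (\ref{gram}), reflections at adjacent vertices commute. So we get a
representation of the graph product $W$ with $n_s=3$ for even $s$ and $n_s=2$
for odd $s$.

Let $a$ and $c$ be the Heisenberg translations by $(6-6i,0)$ and $(0,4)$. The
group $P=\langle a,c\rangle\cong\mathbb Z^2$ preserves each slab and the parity
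of vertices, and it acts freely on $\mathcal G$ with finite quotient. Since
$pR_sp^{-1}=R_{ps}$ for $p\in P$, we obtain a homomorphism
\[G=W\rtimes P\to\PU.\]

Call $s\in L_-$ and $u\in L_+$ a {\it tangent pair} if their projections differ
by $1+i$ and $m(s,u)=0$. By (\ref{mod}) and the shift in the definition of
$L_+$, each vertex with $x+y=\pm1$ belongs to exactly one tangent pair.

To each simple $g\in W$ we attach the balls (\ref{balls}), where $\alpha$
depends on the support of $g$ as in the following table. The values of $r_g$
come from (\ref{center}).
\[
\begin{array}{l|c|c|c|c}
\text{support}&r_g&\alpha&\text{radius of }A_g&\text{radius of }B_g\\ \hline
\text{odd vertex}&2^{-1/2}&1&2^{-1/2}<0.708&2^{-1/2}<0.708\\
\text{even vertex}&3^{-1/4}&6/5&<0.912&<0.634\\
\text{edge}&13^{-1/4}&5/6&<0.439&<0.632
\end{array}
\]

The centers $g^{\pm1}\infty$ of the balls are also given by (\ref{center}). For
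an odd vertex the center is the vertex itself. For an even vertex $(z,v)$ the
centers are $(z,v\pm\frac1{2\sqrt3})$, where $\frac1{2\sqrt3}<0.289$. Any edge
can be put in {\it standard position} by a translation and a rotation, meaning
that its even end is $(0,0)$, its odd end is $(1,0)$, and its slab lies in $L$.
Its centers are then
\begin{equation}\label{edge}
e_\pm=\Bigl(\frac{7\pm i\sqrt3}{13},\ \mp\frac{3\sqrt3}{26}\Bigr).
\end{equation}
Hence, if $p=(z,v)$ is a center belonging to an edge with midpoint
$p_0=(z_0,v_0)$, then
\begin{equation}\label{near}
|z-z_0|=\tfrac{\sqrt{13}}{26}<0.139,\qquad
|m(p,p_0)|=\tfrac{\sqrt3}{26}<0.067.
\end{equation}
The family of balls is $P$-invariant and locally finite in
$S\setminus\{\infty\}$, and it lies in the region $|x+y|<9$.

\section{Discreteness}
\begin{lem}\label{disjoint}
Let $(g,g')$ be admissible. Then $A_g\cap B_{g'}=\emptyset$. Moreover,
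$A_g\cap\overline{B_{g'}}=\emptyset$ unless $g$ and $g'$ are the reflections at
a tangent pair.
\end{lem}
\begin{proof}
Let $\sigma$ be the sum of the two radii. Let $d$ be the Cygan distance between
the two centers, $\ell$ the distance between their projections, and $m$ the
value of $m(\cdot,\cdot)$ on them, so that $d^4=\ell^4+m^2$. We show that
$d>\sigma$, except for tangent pairs, where $d=\sigma$.

{\it Two vertices.} They are distinct and not adjacent, and $\sigma<1.62$. So we
may assume $\ell<2$. If $\ell\le1$, the vertices lie in one slab, and
(\ref{mod}) gives $|m|>4-0.578$, so $d>1.8$. If $\ell=\sqrt2$ and they lie in
one slab, then they have the same parity, so $\sigma<1.546$. Here
$|m|>2-0.578$, and hence $d^4>6>\sigma^4$. If $\ell=\sqrt2$ and they lie in
different slabs, then both are odd and $d\ge\sqrt2=\sigma$, with equality only
for a tangent pair.

{\it Two edges.} They are disjoint, and $\sigma<1.071$. If the projections of
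their midpoints are at least $\sqrt2$ apart, then $\ell>1.13$ by (\ref{near}).
Otherwise these projections are at most $1$ apart, the edges lie in one slab,
and their projections either meet or are opposite sides of a unit square. Let
$m_0$ be the value of $m(\cdot,\cdot)$ on the midpoints. In the first case some
$c^j$ with $j\ne0$ moves one edge so that it meets the other, and midpoints of
edges that meet have $|m(\cdot,\cdot)|\le1/2$; so $|m_0|\ge7/2$. In the second
case $m_0\equiv2\pmod4$. By (\ref{three}) and (\ref{near}), in both cases
\[|m|>2-2(0.067)-2(0.139)-2(0.139)(1.139)>1.27>\sigma^2.\]

{\it An edge and a vertex $u$.} In either order, $\sigma<1.544$. Put the edge in
standard position. By symmetry we may assume that the center in question is
$e_+$. The next table lists the ends of the edge and their six neighbors in $L$,
with values rounded to three places.
\[
\begin{array}{c|c|r|r}
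u&\text{parity}&\ell^2\ \ &m(e_+,u)\\ \hline
(0,0)&\text{even}&0.308&-0.200\\
(1,0)&\text{odd}&0.231&0.067\\ \hline
(i,0)&\text{odd}&1.041&-1.277\\
(-i,0)&\text{odd}&1.574&0.877\\
(-1,0)&\text{odd}&2.385&-0.466\\
(1+i,-2)&\text{even}&0.964&0.990\\
(1-i,2)&\text{even}&1.497&-0.856\\
(2,0)&\text{even}&2.154&0.333
\end{array}
\]
For even $u$, passing from $u$ to one of its centers changes the last column by
less than $0.289$. So $|m|<1.28$ in all eight cases.

If the projection of $u$ does not occur in the table, then it is at distance at
least $\sqrt{13}/2$ from $1/2$, and $\ell>1.66>\sigma$. If it does occur, then
$u$ lies in the slab of the edge, so $u$ is the image of a listed point under
some $c^j$. If $j\ne0$, then $|m|>2.72>\sigma^2$.

Finally suppose that $u$ itself is listed. Admissibility forces $g$ to be
supported on the edge and $u$ to be one of the last six points. Thus
$\sigma<1.147$ for odd $u$, and $\sigma<1.073$ for even $u$. In four of the six
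cases $\ell^2>1.49>\sigma^2$. For $u=(i,0)$ we have $d^4>2.6>1.147^4$. For
$u=(1+i,-2)$ we have $d^4>0.96^2+0.70^2>1.41>1.073^4$.
\end{proof}

\begin{thm}\label{discrete}
The homomorphism $G\to\PU$ is faithful and discrete.
\end{thm}
\begin{proof}
Apply Lemma~\ref{comb} with $H=P$, taking for $U$ a small ball in the region
$x+y>9$.
\end{proof}

From now on we identify $G$ with its image.

\section{An invariant component}
\begin{thm}\label{component}
The group $G$ preserves a component of $\Omega(G)$.
\end{thm}
\begin{proof}
Let $\Xi$ be the complement in $S\setminus\{\infty\}$ of all the closed balls
$\overline{B_g}$. This open set misses the orbit $G\infty$ by
Lemma~\ref{comb}(1). As $G$ is nonelementary, its limit set lies in the closure
of that orbit, so $\Xi\subset\Omega(G)$. The half-spaces $x+y>9$ and $x+y<-9$
lie in $\Xi$ and are $P$-invariant. It is enough to join them, inside
$\Omega(G)$, to each other and to a fixed point of each $R_s$.

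We use the following test. Let $p_0=(z_0,v_0)$ be a vertex or the midpoint of an
edge, and let $g$ be supported on that vertex or edge. Then
\begin{equation}\label{test}
p=(z,v)\notin\overline{B_g}\quad\text{if}\quad
|z-z_0|\ge0.78\ \text{ or }\ |m(p,p_0)|\ge0.7.
\end{equation}
For an odd vertex this is clear, and for an even vertex it holds because
$0.7-0.289>0.634^2$. For an edge it follows from (\ref{three}) and (\ref{near}),
since $0.78-0.139>0.632$ and $0.7-0.067-2(0.139)(0.78)>0.632^2$. We say that
$p_0$ is {\it close} to $p$ if $|z-z_0|<0.78$.

For a vertex $s=(z,v)$ put $s^*=(z,v+2)$. We consider three kinds of horizontal
paths. In each case we choose coordinates in which $s=(0,0)$ and the slab of $s$
lies in $L$.

(a) Take the ray from $s^*$ that is parallel to the $x$-axis and points away
from the other slab. Its points are $p=(t,2)$ with $t$ real. If $p_0$ is close
to $p$, then either $z_0$ is real and $m(p,p_0)\equiv2\pmod4$, or $z_0=j\pm i/2$
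with $|t-j|<1$ and $m(p,p_0)\equiv2\pm(j-t)\pmod4$. By (\ref{test}) the ray lies
in $\Xi$. It joins $s^*$ to one of the two half-spaces.

(b) For a tangent pair $s,u$, take the segment from $s^*$ to $u^*$. Its points
are $p=(t+it,2)$ with $0\le t\le1$. Up to powers of $c$, a point $p_0$ close to
$p$ is $s$, $u$, or the midpoint of an edge at $s$ or $u$. Modulo $4$ the
corresponding values of $m(p,p_0)$ are $2$, $2\pm t$ and $2\pm(1-t)$. So the
segment lies in $\Xi$. Together with (a), this joins the two half-spaces.

(c) For any vertex $s$, move horizontally from $s$ along a diagonal of the grid
on which the original coordinate $x+y$ is constant. After a rotation this gives
the points $p_t=(t+it,0)$, and we let $1/2\le t\le1$. The point $p_{1/2}$ is
fixed by $R_s$, and $p_1=s_1^*$ for a vertex $s_1$ of the same slab. Nothing in
the other slab is close to $p_t$. Modulo $4$, the values of $m(p_t,p_0)$ for
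close points $p_0$ are as follows: $0$ for vertices over $0$; $\pm2t$ for
vertices over $1$ and $i$; $2$ for vertices over $1+i$; $\pm t$ for midpoints
over $1/2$ and $i/2$; and $\pm(1+t)$ for midpoints of edges whose projection
ends at $1+i$. So (\ref{test}) leaves only $s$ itself and two edges at $s$.

By symmetry we need only treat the edge from $(0,0)$ to $(1,0)$. Its centers are
$e_\pm$ if $s$ is even, and
$\bigl(\frac{6\pm i\sqrt3}{13},\mp\frac{\sqrt3}{26}\bigr)$ if $s$ is odd. For
each of these four points $p'=(z',v')$, both $|t+it-z'|^2$ and $m(p_t,p')$
increase for $t\ge1/2$, and at $t=1/2$ they exceed $0.135$ and $0.394$
respectively. Since $0.135^2+0.394^2>0.17>0.632^4$, the path misses the closed
balls $\overline{B_g}$ of this edge.

If $s$ is even, its balls $\overline{B_g}$ have radius less than $1/\sqrt2$, so
the whole path lies in $\Xi$. If $s$ is odd, the path lies in $\Xi$ except for
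the point $p_{1/2}\in\overline{B_{R_s}}$. In that case choose an $R_s$-invariant
neighborhood $U$ of $p_{1/2}$ that misses $\infty$ and every $B_g$ with
$g\ne R_s$. If $w\infty\in U$ with $w\in W$, then the normal form of $w$ is
$R_sg_2\cdots g_k$. The point $g_2\cdots g_k\infty$ is then in $U$ too, yet it
is $\infty$ or lies in $B_{g_2}$, which is impossible. Hence $U$ misses
$G\infty$, and $p_{1/2}\in\Omega(G)$.
\end{proof}

\section{A free normal subgroup}
We give each vertex $s$ of $\mathcal G$ a {\it class} $\chi(s)$. For even $s$ it
is $x-y\in\mathbb Z/3$. For odd $s$ it is $x\in\mathbb Z/2$ on $L_-$ and
$x+1\in\mathbb Z/2$ on $L_+$. The group $P$ preserves classes, and the two
vertices of a tangent pair have the same class. Let $\Phi_{ij}$ be the graph
obtained from $\mathcal G$ by deleting the even vertices of class $i$ and the
odd vertices of class $j$.

\begin{lem}\label{links}
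On the vertices of each $\Phi_{ij}$ there are real functions $f^+$ and $f^-$
that take different values at adjacent vertices, satisfy
$f^\pm(a^kc^ns)=f^\pm(s)+n$, and have the following property. Each vertex of
$\Phi_{ij}$ has exactly one neighbor in $\Phi_{ij}$ at which $f^+$ is smaller,
and exactly one at which $f^-$ is larger.
\end{lem}
\begin{proof}
Consider the projection of $\Phi_{ij}$. Call the level sets of $x+y$ rows and
those of $x-y$ columns. Deleting an even class removes every sixth column, and
this cuts the strips into blocks with seven rows and five columns. Label the
vertices of a block by (row, column), counting from $1$. After reversing the
order of the rows if necessary, the remaining odd vertices are
\[(1,3),\ (3,1),\ (5,3),\ (3,5),\ (7,1),\ (7,5).\]
The first four are the corners of a square with side $2$ in the $z$-plane. The
six even vertices of the block are the midpoints of its sides and of the
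segments from $(5,3)$ to $(7,1)$ and $(7,5)$. So the block is a cycle of length
$8$ with two tails.

The cycle encloses area $4$. Therefore each component of $\Phi_{ij}$ is a line
with finite tails attached, its stabilizer in $P$ is $\langle c^4\rangle$, and
$c^4$ shifts the line by eight edges. On one component in each $P$-orbit, let
$f^\pm$ increase by $1/2$ at each step along the line in the direction of this
shift, and change by $\pm1$ at each step away from the line. Extend to the other
components by the rule $f^\pm(a^kc^ns)=f^\pm(s)+n$.
\end{proof}

Let $\theta=(\theta_3,\theta_2)\co W\to\mathbb Z/3\times\mathbb Z/2$ send $R_s$
to $(1,0)$ for even $s$ and to $(0,1)$ for odd $s$. Put
$G'=(\ker\theta)\rtimes P$, a subgroup of index six in $G$.

We build a square complex $X$ with vertex set $W$. Draw an oriented edge with
label $s$ from $w$ to $wR_s$ whenever $\theta_{n_s}(w)\ne\chi(s)$. Then each
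coset $w\langle R_s\rangle$ spans an oriented path of length $n_s-1$. If $s$ and
$t$ are adjacent, they have different parity, so each coset
$w\langle R_s,R_t\rangle$ spans the $1$-skeleton of a product of two such paths.
Fill in the two squares of this product.

The complex $X$ is connected and simply connected. Indeed, each defining
relation of $W$ is read inside one of the above cosets, and these span
contractible subcomplexes. So the identity of $W$ extends to a map from the
Cayley $2$-complex of $W$ to $X$ under which every edge loop of $X$ is the image
of a loop.

Opposite sides of a square have parallel orientations. Hence there is a function
$h\co W\to\mathbb Z$ with $h(1)=0$ that increases by $1$ along every oriented
edge. Each edge and each square has a top vertex and a bottom vertex. If
$\theta(w)=(i,j)$, then the edges and squares with bottom $w$ correspond,
through their labels, to the vertices and edges of $\Phi_{ij}$. Those with top
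$w$ correspond in the same way to the vertices and edges of $\Phi_{i-1,j-1}$.

The group $G'$ acts on $X$ by $(wp)\cdot w'=wpw'p^{-1}$. The element $wp$
preserves $\theta$ and the orientations, changes a label $s$ to $ps$, and adds
$h(w)$ to $h$. There are six orbits of vertices and finitely many orbits of
edges. The stabilizer of a vertex $w$ is $wPw^{-1}$, and stabilizers of edges
are trivial.

Since $\mathcal G/P$ is finite, there is an integer $Q$ such that
$|f(s)-f'(t)|<Q$ for any two functions $f,f'$ from Lemma~\ref{links} and any
equal or adjacent vertices $s,t$ in their domains. Define a homomorphism
\[\psi\co G'\to\mathbb Z,\qquad\psi(wa^kc^n)=Q\,h(w)+n,\]
and let $F=\ker\psi$.

\begin{thm}\label{kernel}
The group $F$ is free of finite rank $\ge2$.
\end{thm}
\begin{proof}
For an edge $e$ with label $s$, top $w^+$ and bottom $w^-$, set
\[\lambda^\pm(e)=Q\,h(w^\pm)+f^\pm(s).\]
Here $f^+$ is taken on the graph that describes the cells with top $w^+$, and
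$f^-$ on the graph that describes the cells with bottom $w^-$. Then
$\lambda^\pm(ge)=\lambda^\pm(e)+\psi(g)$ for $g\in G'$. So $\lambda^\pm$ is
$F$-invariant, and the edges on which it takes values in a given bounded
interval form finitely many $F$-orbits.

By the choice of $Q$, the function $\lambda^+$ is larger on the two sides of a
square that meet at its top than on the other two. By Lemma~\ref{links}, each
square therefore has a unique side on which $\lambda^+$ is largest, its
{\it high side}, and each edge is the high side of exactly one square. Likewise
each square has a unique {\it low side}, on which $\lambda^-$ is smallest, and
each edge is the low side of exactly one square.

Choose $C$ with $|\lambda^+(e)-\lambda^-(e')|<C$ whenever $e,e'$ are sides of
one square. Let $X_0$ consist of all vertices, of the edges with
$\lambda^+\le C$ and $\lambda^-\ge-C$, and of the squares bounded by such edges.
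We recover $X$ from $X_0$ in two stages. First add the edges with
$\lambda^-<-C$ in order of decreasing $\lambda^-$, each together with the square
of which it is the low side. The other three sides of this square have larger
$\lambda^-$ and satisfy $\lambda^+\le C$, so they are already present. We now
have all edges with $\lambda^+\le C$ and all squares bounded by them. Next add
the remaining edges in order of increasing $\lambda^+$, each together with the
square of which it is the high side. Every addition is an elementary expansion,
so $X_0$ is connected and simply connected.

The complex $X_0$ is $F$-invariant and has finitely many orbits of edges and
squares. Consider those of its squares whose high sides have the greatest value
of $\lambda^+$. Such a high side lies in no other square of $X_0$, since it
would be the high side of that square as well. So these squares can be collapsed
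$F$-equivariantly from their high sides. After finitely many repetitions we are
left with an $F$-invariant tree.

The group $F$ acts on this tree without inversions, with trivial edge
stabilizers and finitely many orbits of edges. As $\psi(wa^kc^nw^{-1})=n$, the
stabilizer in $F$ of a vertex $w$ is the infinite cyclic group
$w\langle a\rangle w^{-1}$. There are at least six orbits of vertices. Hence $F$
is a free product of finitely many, and at least six, infinite cyclic groups.
\end{proof}

\section{Counting cusps}
Fix a tangent pair $s,u$, and let $\xi$ be the midpoint of the horizontal
segment between them. Both $R_s$ and $R_u$ fix $\xi$. In coordinates where
$\xi=\infty$ they are half-turns about distinct vertical lines, so
$\gamma=R_sR_u$ is a nontrivial Heisenberg translation in those coordinates. Let
$D=\langle R_s,R_u\rangle$; then $D\cap G'=\langle\gamma\rangle$.

Since $\chi(s)=\chi(u)$, the path $1,\,R_s,\,R_sR_u$ in $X$ goes up along one
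edge and down along the other. Thus $h(\gamma)=0$, and $\gamma\in F$.

Let $\Gamma$ be a torsion-free discrete group containing $\gamma$. By a
{\it cusp region} for $\gamma$ in $\Gamma$ we mean an open set
$V\subset S\setminus\{\xi\}$ such that $V\cup\{\xi\}$ is precisely invariant
under $\langle\gamma\rangle$ in $\Gamma$, and $\langle\gamma\rangle$ acts
cocompactly on $S\setminus(V\cup\{\xi\})$. Note that $V\subset\Omega(\Gamma)$.
We use the same term for conjugates of $\gamma$ in $\PU$.

\begin{lem}\label{cusps}
The elements $\gamma_n=c^n\gamma c^{-n}$, $n\in\mathbb Z$, have cusp regions
$V_n$ in $F$ such that the $F$-orbits of the sets $V_n\cup\{c^n\xi\}$ are
pairwise disjoint.
\end{lem}
\begin{proof}
The point $\xi$ lies in both $A_{R_s}=\overline{B_{R_s}}$ and
$A_{R_u}=\overline{B_{R_u}}$. Any other simple element $g$ is supported in one
slab, so it forms an admissible pair, in both orders, with that one of $R_s,R_u$
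which belongs to the other slab. By Lemma~\ref{disjoint},
$\xi\notin A_g\cup\overline{B_g}$. Hence $\xi$ has an open neighborhood $O$ that
misses $A_g\cup B_g$ for all $g\ne R_s,R_u$, and is disjoint from $pO$ for all
$p\in P\setminus\{1\}$.

The group $D$ acts properly on $S\setminus\{\xi\}$, so the $D$-orbit of the
compact set $S\setminus O$ is closed there. Let $V$ be the complement of this
orbit in $S\setminus\{\xi\}$. The set $V\cup\{\xi\}$ is $D$-invariant and lies
in $O$. We claim that it is precisely invariant under $D$ in $G$.

Suppose that it meets its image under $pw$, where $p\in P$ and $w\in W$.
Multiplying on both sides by elements of $D$, we may assume that $w$ has as few
syllables as possible. If $w\ne1$ has normal form $g_1\cdots g_k$, then
$g_k\ne R_s,R_u$ and $g_1\ne R_{p^{-1}s},R_{p^{-1}u}$. By Lemma~\ref{comb}(1),
$wO\subset B_{g_1}$, and this ball misses $p^{-1}O$, a contradiction. So $w=1$,
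and then $p=1$. This proves the claim.

Put $V_n=c^nV$. Suppose $f\in F$ carries a point of $V_n\cup\{c^n\xi\}$ into
$V_k\cup\{c^k\xi\}$. Then $c^{-k}fc^n\in D\cap G'=\langle\gamma\rangle$.
Applying $\psi$ gives $k=n$, and so $f\in\langle\gamma_n\rangle$.
\end{proof}

The quotient $(S\setminus\{\xi\})/\langle\gamma\rangle$ is homeomorphic to
$S^1\times\mathbb R^2$. Let $V(r)\subset S$ be the preimage of
$S^1\times\{y\in\mathbb R^2\co|y|\ge r\}$. Any cusp region contains $V(r)$ for
large $r$.

\begin{lem}\label{ends}
Let $V$ be a cusp region for $\gamma$ in $\Gamma$, and let $V(r)\subset V$ with
$r>0$. Then $V(r)/\langle\gamma\rangle\cong T^2\times[0,\infty)$ is properly
embedded in $\Omega(\Gamma)/\Gamma$. If $\Gamma$ has infinitely many cusp
regions with disjoint orbits, then the first Betti number of
$\Omega(\Gamma)/\Gamma$ is infinite.
\end{lem}
\begin{proof}
The set $V(r)$ is closed in $\Omega(\Gamma)$, so for the first assertion it
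suffices to show that its translates are locally finite there. Suppose that
$g_kp_k\to p\in\Omega(\Gamma)$, where $p_k\in V(r)$ and the cosets
$g_k\langle\gamma\rangle$ are distinct and nontrivial. Fix $p'\in V$. Since
$g_k^{-1}p'\notin V\cup\{\xi\}$, we may choose the coset representatives so that
the points $g_k^{-1}p'$ lie in a compact set $K$ disjoint from $V\cup\{\xi\}$. A
subsequence of $g_k^{-1}$ converges to a constant, uniformly on compact subsets
of $\Omega(\Gamma)$. Evaluating at $p'$ and at $g_kp_k$, we find that the
constant lies in both $K$ and $V(r)\cup\{\xi\}$. This is impossible.

Cutting off $k$ such ends leaves an oriented $3$-manifold whose boundary
consists of $k$ tori, and which is a deformation retract of
$\Omega(\Gamma)/\Gamma$. The classes in the first rational homology of the
boundary that vanish in this manifold form an isotropic subspace for the
intersection form. So the first Betti number is at least $k$.
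\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
The group $F$ is discrete and free of finite rank by Theorems~\ref{discrete}
and~\ref{kernel}. It preserves a component of $\Omega(F)$ by
Theorem~\ref{component}, because $\Omega(G)\subset\Omega(F)$. By
Lemma~\ref{cusps}, the points $c^n\xi$ lie in distinct $F$-orbits and have
stabilizers $\langle\gamma_n\rangle$, which are thus pairwise nonconjugate
maximal parabolic subgroups. Lemma~\ref{ends} gives the last assertion.
\end{proof}

\section{Closing up the surface}
\begin{proof}[Proof of Theorem~\ref{closing}]
Let $\Omega_0$ be the invariant component, and let $\Sigma$ be a compact planar
surface with fundamental group $F$. The quotient $Y=\Omega_0/F$ is a connected
contact $3$-manifold, and $\pi_1(Y)\to F$ is onto. So the boundary curves of
$\Sigma$ are represented by disjoint embedded circles in $Y$, which we may take
to be Legendrian~\cite[\S3.3]{Gei}. We shall cover each circle by a necklace of
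reflections.

{\it Inscribing a polygon.} Fix one of the circles. It lifts to a horizontal
curve $p(t)=(z(t),v(t))$ with stabilizer $\langle b\rangle$ and
$p(t+1)=b\,p(t)$, where $b\in F$ is a boundary element. Since $b$ is parabolic
or loxodromic, we may choose coordinates in which it fixes $\infty$. Then $b$
multiplies the Cygan metric by some $k>0$, and $z(t)$ is an immersion.

We claim that for every large $n$ there are points $p_j=(z_j,v_j)$,
$j\in\mathbb Z$, and a number $\ell>0$ such that
\begin{equation}\label{polygon}
p_{j+n}=b\,p_j,\qquad m(p_j,p_{j+1})=0,\qquad|z_{j+1}-z_j|=\ell k^{j/n},
\end{equation}
and such that, as $n\to\infty$, the polygon with these vertices converges to the
curve, together with its tangent directions.

To see this, perturb $z(t)$ on $[0,1]$ to
$z_\varepsilon=z+i\varepsilon\phi\dot z$, where $\phi\ge0$ is a nonzero bump
function supported in $(0,1)$. Lift $z_\varepsilon$ horizontally, starting at
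$p(0)$. The final $v$-coordinate of the lift has derivative
$\pm4\int\phi|\dot z|^2\,dt\ne0$ with respect to $\varepsilon$ at
$\varepsilon=0$. Now step along $z_\varepsilon$ from $z(0)$ by $n$ chords of
lengths $\ell k^{j/n}$, $0\le j<n$. For large $n$ and $\ell=O(1/n)$, the
parameter reached is continuous in $(\ell,\varepsilon)$ and strictly increasing
in $\ell$. So there is a value of $\ell$, continuous in $\varepsilon$, for which
the last chord ends at $z(1)$. The horizontal lifts of these polygons converge
to the lift of $z_\varepsilon$, uniformly for small $\varepsilon$. By the
intermediate value theorem there are $\varepsilon_n\to0$ for which the lifted
polygon ends exactly at $p(1)$. Extending it by powers of $b$ proves the claim.

{\it The necklace.} Let $I_j$ be the complex reflection of order two with center
$p_j$ and radius $r_j$, where
\[r_j^2=\frac{\ell^2k^{2j/n}}{1+k^{2/n}}.\]
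Then $bI_jb^{-1}=I_{j+n}$. Also $r_j^2+r_{j+1}^2=|z_{j+1}-z_j|^2$, so $I_j$ and
$I_{j+1}$ commute by (\ref{gram}) and (\ref{polygon}). Attach to $I_j$ and
$I_jI_{j+1}$ the balls (\ref{balls}) with $\alpha=1$. This family of balls is
$b$-invariant, so we can transport the reflections and the balls by $F$ to all
other lifts of the circle.

Do this for each circle, always with $n$ even. We obtain an $F$-invariant family
of reflections, indexed by the vertices of a graph which is a disjoint union of
lines, one for each boundary line of the universal cover of $\Sigma$. Let $W_0$
be the graph product of groups of order two over this graph, and let $E$ be the
union of the balls.

We check the hypotheses of Lemma~\ref{comb} when all the numbers $n$ are large.
By (\ref{center}), in units of the length $|z_{j+1}-z_j|$, the balls of $I_j$
have center $p_j$ and radius $1/\sqrt2+o(1)$. The balls of $I_jI_{j+1}$ have
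radius $1/2+o(1)$, and their center is on the side $p_jp_{j+1}$, at
$1/2+o(1)$ of its length. Consider an admissible pair on one line. According as
it involves two vertices, a vertex and an edge, or two edges, the centers are
separated along the polygon by at least $2$, $3/2$ or $2$ sides, up to $o(1)$.
The corresponding sums of radii tend to $\sqrt2$, $(1+\sqrt2)/2$ and $1$, each
less than $0.81$ of the separation.

There is $\delta>0$ such that, for all large $n$, the projected polygon has
nearly parallel sides of nearly equal length over any parameter interval of
length $\delta$. So the two balls have disjoint projections if their centers
are within parameter distance $\delta$. The circles are disjoint and embedded in
$Y$, and the balls shrink uniformly as $n\to\infty$. Hence, for large $n$, two
balls can meet only if they lie on the same lift within parameter distance
$\delta$. Finally, $E/F$ is a compact subset of a thin neighborhood of the
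circles, so there is an open set $U$ as in Lemma~\ref{comb}(3). We conclude that
$W_0\rtimes F$ embeds in $\PU$ as a discrete group.

{\it The surface.} Divide each boundary circle of $\Sigma$ into $n$ arcs, with
the $n$ chosen for that circle, and declare the arcs to be mirrors meeting at
right angles. The fundamental group of the resulting orbifold is $W_0\rtimes F$
\cite{Dav}. Color the mirrors on each circle alternately with two colors. This
defines a homomorphism $W_0\rtimes F\to(\mathbb Z/2)^2$ that is trivial on $F$.
Its kernel $\Gamma$ is the fundamental group of a closed orientable surface $M$
made of four copies of $\Sigma$, and
\[\chi(M)=4\chi(\Sigma)-\sum n.\]
The numbers $n$ are arbitrary large even integers, so every large genus occurs.
The projection $W_0\rtimes F\to F$ restricts to a retraction of $\Gamma$ onto
$F$.

Conjugation by $I_j$ is induced by an orientation-reversing homeomorphism of
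$M$, so it changes the sign of $\tau$. On the other hand $I_j\in\PU$, and $\tau$
is invariant under conjugation in $\PU$. Hence $\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply the above construction to the group $F$ of Theorem~\ref{free}. This gives
a discrete group $\Gamma\cong\pi_1(M)$ with $\tau=0$. The set $E$ lies in
$\Omega(F)$, so it contains none of the points $c^n\xi$. Since $E/F$ is compact,
Lemma~\ref{ends} allows us to shrink each cusp region $V_n$ of
Lemma~\ref{cusps} to a cusp region disjoint from $E$.

By Lemma~\ref{comb}(2), an element of $\Gamma$ that carries a point of
$V_n\cup\{c^n\xi\}$ into $V_k\cup\{c^k\xi\}$ belongs to $F$. So the $V_n$ are
cusp regions in $\Gamma$, and the sets $V_n\cup\{c^n\xi\}$ have pairwise
disjoint $\Gamma$-orbits. Therefore the groups $\langle\gamma_n\rangle$ are
pairwise nonconjugate maximal parabolic subgroups of $\Gamma$. The assertions
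about $\Omega(\Gamma)/\Gamma$ follow from Lemma~\ref{ends}.
\end{proof}

\end{document}
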